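\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\EE{\mathbb E}\def\NN{\mathbb N}\def\PP{\mathbb P}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cI{\mathcal I}\def\cY{\mathcal Y}\def\cH{\mathcal H}\def\cA{\mathcal A}
\def\fS{\mathfrak S}
\def\bu{\mathbf u}\def\bv{\mathbf v}
\def\sG{\mathsf G}\def\sC{\mathsf C}\def\sD{\mathsf D}
\let\epsilon\varepsilon
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{Ramsey sets are density Ramsey}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
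A finite configuration $A$ is \emph{Ramsey} if every finite coloring of $\RR^\infty$ has a monochromatic congruent copy of $A$. It is \emph{density Ramsey} if for every $\delta>0$ there is a finite configuration $Y$ all of whose subsets of size at least $\delta|Y|$ contain a congruent copy of $A$. Frankl and R\"odl proved that simplices are density Ramsey, and R\"odl and Sales asked whether regular polygons are. We prove that every Ramsey set is density Ramsey, so the two notions coincide.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\RR^\infty$ be the space of finitely supported real sequences, with the Euclidean norm and standard basis $e_1,e_2,\ldots$. A \emph{configuration} is a nonempty subset of $\RR^\infty$. A \emph{copy} is an isometric image, so no change of scale is allowed. We write $Y\to(A)_r$ if every $r$-coloring of $Y$ is constant on some copy of $A$. A finite configuration $A$ is \emph{Ramsey} if $\RR^\infty\to(A)_r$ for all $r$.

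Erd\H os, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS} showed that Ramsey sets are spherical and that bricks are Ramsey. Simplices were added by Frankl and R\"odl \cite{FR90}, and regular polygons by K\v r\'i\v z \cite{K91}. Recently P\'alv\"olgyi \cite{P26} gave a spherical set that is not Ramsey, and a preprint of OpenAI \cite{OAI} characterized Ramsey sets by an algebraic condition (Theorem~\ref{thm:oai} below). This paper is about the corresponding density problem.

\begin{definition}
A finite configuration $A$ is \emph{density Ramsey} if for every $\delta>0$ there is a finite configuration $Y$ such that every $Z\subseteq Y$ with $|Z|\ge\delta|Y|$ contains a copy of $A$.
\end{definition}

Looking at the largest color class, one sees that a density Ramsey set is Ramsey. The theorem of \cite{FR90} was proved in this stronger form, and the density Ramsey sets we know of in the literature are the subsets of products of simplices. (See \cite{GL} for related results on measurable subsets of spheres.) R\"odl and Sales \cite[Question 5.2]{RS} asked whether regular polygons are density Ramsey. They also showed that there is no implication from coloring to density inside a fixed host: for a simplex or a brick $A$ there is a configuration $Y$ with $Y\to(A)_r$ for all $r$, in which every finite set has an $A$-free part of relative size at least $1/4$. The density Hales--Jewett theorem \cite{FK91} does not settle the matter either, since it finds a dilate of $A$ at a scale that cannot be prescribed.

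Our main result solves the density problem for all configurations.

\begin{theorem}\label{thm:main}
A finite configuration is density Ramsey if and only if it is Ramsey.
\end{theorem}

Thus the criterion of \cite{OAI} also characterizes the density Ramsey sets, and the question of R\"odl and Sales has a positive answer. No symmetry is needed. For example, every set of at most five points on a circle is Ramsey \cite{OAI} and hence density Ramsey, although almost no cyclic quadrilateral embeds in a finite transitive set \cite{LRW}.

Averaging over the translates of $Y$ gives another form of the theorem. If $A$ is Ramsey and $n\ge n_0(A,\delta)$, then $A$ has a copy in every subset of $\RR^n$ to which some translation invariant, finitely additive probability measure on $2^{\RR^n}$ gives mass at least $\delta$. The subset need not be Lebesgue measurable.

The proof passes through a notion that was introduced in \cite{RS} to separate coloring from density. A countable configuration $U$ is \emph{robust} if $U\to(Z)_r$ for every finite $Z\subseteq U$ and every $r$. Theorem~\ref{thm:main} follows at once from the next two results.

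\begin{theorem}\label{thm:robust}
Every Ramsey set is contained in a robust configuration.
\end{theorem}

\begin{theorem}\label{thm:density}
Every finite subconfiguration of a robust configuration is density Ramsey.
\end{theorem}

Theorem~\ref{thm:robust} amounts to saying that Ramsey sets have Ramsey hosts. Sagdeev \cite{S26} remarked, without proof, that this should be deducible from \cite{OAI}. We obtain it by carrying an additional conserved quantity through the construction of \cite{OAI}.

Most of the work is in Theorem~\ref{thm:density}, which is independent of \cite{OAI}. Its proof follows the outline of Furstenberg's proof of Szemer\'edi's theorem \cite{F77,F81}, with a coloring theorem used for compact extensions as in \cite{BL96}. The new difficulty is that the scale is fixed, so averaging over differences does not project onto the invariant functions. We replace these by \emph{stable} functions, which change little under small translations, and we show that they behave like functions of independent Gaussian variables. We then show that, relative to a factor containing all stable functions, every further obstruction is almost periodic on the cells of a random partition of the space.

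Section~\ref{sec:robust} proves Theorem~\ref{thm:robust}. Sections~\ref{sec:gauss} and~\ref{sec:cells} develop the two tools just described, and Section~\ref{sec:density} combines them to prove Theorem~\ref{thm:density}.

\section{Ramsey sets lie in robust configurations}\label{sec:robust}

A \emph{tensor quadratic} on $\RR^n$ is a function of the form
\[
q(x)=\sum_k c_k\,\ell_k(x)\otimes\ell_k(x)\in\RR\otimes_\QQ\RR,
\]
where the sum is finite, the $c_k$ are rational and the $\ell_k$ are real affine functions. It has \emph{weight} $w$ if the quadratic part of the real polynomial $\sum_kc_k\ell_k(x)^2$ is $w\|x\|^2$.

Throughout this section $A=\{a_1,\ldots,a_s\}$ affinely spans $\RR^d$ and $s\ge2$. A tuple of points $(x_1,\ldots,x_s)$ has \emph{weight} $w$ if $\|x_i-x_j\|^2=w\|a_i-a_j\|^2$ for all $i,j$. Such a tuple is the image of $A$ under an affine map that multiplies squared distances by $w$. The following is all that we quote from \cite{OAI}.

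\begin{theorem}[{\cite[Theorem 1.1, Proposition 2.1 and Lemma 4.1]{OAI}}]\label{thm:oai}\leavevmode
\begin{enumerate}
\item[(i)] $A$ is Ramsey if and only if some tensor quadratic of weight $1$ vanishes on $A$.
\item[(ii)] If $A$ is Ramsey and $0<\eta<1$, then some $\RR^\ell$ contains a tuple $(f_1,\ldots,f_s)$ of weight $1$ and a tuple $(g_1,\ldots,g_s)$ of weight $\eta$ such that each $g_i$ is obtained from $f_i$ by a permutation of coordinates, which may depend on $i$.
\end{enumerate}
\end{theorem}

By restriction to the affine hull, the ``if'' part of (i) holds without the spanning assumption. The main result of this section is the following.

\begin{proposition}\label{prop:host}
If $A$ is Ramsey and $r\ge1$, then there is a Ramsey set $Y$ with $Y\to(A)_r$.
\end{proposition}

We use the paths of \cite{OAI}. Let $G$ be the free group on the symbols $[x]$, $x\in\RR^\infty\setminus\{0\}$, and put $[0]=1$. A \emph{path} is a finite sequence of elements of $G^s$. Each term is either a diagonal element $(g,\ldots,g)$, of weight $0$, or an element $([x_1],\ldots,[x_s])$ coming from a tuple of some weight $w$. The \emph{endpoint} of the path is the product of its terms, and its \emph{weight} is the sum of their weights.

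The next lemma, and the averaging over permutations in its proof, are from \cite{OAI}. We include a short proof.

\begin{lemma}\label{lem:paths}
If $A$ is Ramsey and $m\ge2$, then there are two paths with the same endpoint whose weights satisfy $w_1>mw_0$.
\end{lemma}

\begin{proof}
Let $P_\epsilon$ be the set of endpoints of paths of weight at most $\epsilon$. Put $H_\epsilon=P_\epsilon P_\epsilon^{-1}$ and $H=\bigcap_{\epsilon>0}H_\epsilon$.

Given $\bu_0,\bv_0\in P_\epsilon$, define for $i=1,\ldots,s$
\[
\bu_i=\bu_{i-1}\mathbf d_i\bv_{i-1},\qquad \bv_i=\bv_{i-1}\mathbf d_i\bu_{i-1},
\]
where $\mathbf d_i$ is the diagonal element whose entries are inverse to the $i$-th entry of $\bu_{i-1}$. Then $\bu_i$ and $\bv_i$ agree in their first $i$ entries. So $\bu_s=\bv_s$, which is an identity $\bu_0\bu'=\bv_0\bv'$ with $\bu',\bv'\in P_{(2^s-1)\epsilon}$. Writing it as $\bv_0^{-1}\bu_0=\bv'(\bu')^{-1}$, we get $H_\epsilon H_\epsilon\subseteq H_{2^s\epsilon}$. Since $H_\epsilon^{-1}=H_\epsilon$, the set $H$ is a group.

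Next, for $i\ne j$, $g\in G$ and $\epsilon>0$, some element of $P_\epsilon$ has $i$-th entry $g$ and $j$-th entry $1$. For $g=[x]$ and $t=1,\ldots,n$, take a tuple of weight $O(n^{-2})$ whose $i$-th point is $tx/n$ and whose $j$-th point is $(t-1)x/n$. Precede it by the diagonal term with entries $[(t-1)x/n]^{-1}$. The product over $t$ telescopes to the required entries and has weight $O(1/n)$. For $g=[x]^{-1}$, exchange $i$ and $j$ and append the diagonal term with entries $[x]^{-1}$. A general $g$ is handled by concatenation.

Let $G=G_1\supseteq G_2\supseteq\cdots$ be the lower central series. Fix $i$, take one element of $P_\epsilon$ as above for each $j\ne i$, and form their iterated commutator. Its $i$-th entry is any prescribed iterated commutator of $s-1$ elements of $G$, and all its other entries are $1$. It lies in $H_{C\epsilon}$, where $C$ depends only on $s$, and it does not depend on $\epsilon$. So it lies in $H$, and we conclude that $(G_{s-1})^s\subseteq H$.

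Take $f_i,g_i\in\RR^\ell$ from Theorem~\ref{thm:oai}(ii), with $\eta<1/(2m)$. For $x\in\RR^\ell$ put
\[
W_0(x)=[x],\qquad W_{k+1}(x)=\prod_{\tau}W_k(\tau x),
\]
where $\tau$ runs through the coordinate permutations in a fixed order. We claim that $W_k(\pi x)\equiv W_k(x)$ modulo $G_{k+1}$ for every permutation $\pi$. This is trivial for $k=0$. If it holds for $k$, then the elements $W_k(\tau x)$ commute modulo $G_{k+2}$, and replacing $x$ by $\pi x$ only reorders them.

The elements $\mathbf f=(W_s(f_i))_i$ and $\mathbf g=(W_s(g_i))_i$ are endpoints of paths of weights $(\ell!)^s$ and $\eta(\ell!)^s$. By the claim $\mathbf g^{-1}\mathbf f\in H$, so $\mathbf f\bv=\mathbf g\bu$ for some $\bu,\bv\in P_\eta$. This gives two paths with the same endpoint and weight ratio at most $2\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:host}]
By the Hales--Jewett theorem \cite{HJ}, there is $m\ge2$ such that every $r$-coloring of $\{1,\ldots,s\}^m$ has a monochromatic combinatorial line. Take the paths of Lemma~\ref{lem:paths}, with common endpoint $(h_1,\ldots,h_s)$. All points occurring in them lie in some $\RR^D$. If a tensor quadratic $q$ vanishes at $0$, we extend it to a homomorphism on the group generated by the corresponding symbols, by $q([x])=q(x)$.

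We first lengthen the paths so that a tensor quadratic of weight $1$ takes the same value on all entries of the endpoint. Let $q_0(x)=\sum_{j\le D}x_j\otimes x_j$. Summing along the lighter path, we find a tensor quadratic $\tilde q$ of weight $w_0$ on $\RR^d$ with $q_0(h_i)=\tilde q(a_i)$ for all $i$. Choose $\lambda>0$ such that $w:=w_0+\lambda^2$ satisfies $w_1+\lambda^2=mw$. Multiplying the affine functions in Theorem~\ref{thm:oai}(i) by $\sqrt w$ gives a tensor quadratic $q_A$ of weight $w$ that vanishes on $A$. On $V=\RR^D\times\RR^d$ define
\[
q(x,y)=q_0(x)+(q_A-\tilde q)(y/\lambda)-(q_A-\tilde q)(0).
\]
This has weight $1$ and satisfies $q(x,0)=q_0(x)$. Append the term $([(0,\lambda a_i)])_i$ to both paths. Their weights become $w$ and $mw$, and $q$ is constant on the entries of the new endpoint.

Let $(b_1,\ldots,b_s)$ be the $N$-th power of this endpoint, where $N=(m-1)\,m!$, and put $W=Nmw$. For every $1\le t\le m$,
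\begin{equation}\label{eq:weights}
(b_1,\ldots,b_s)\text{ is the endpoint of a path of weight }W/t.
\end{equation}
Indeed, use the heavier path in $\frac{N(m-t)}{t(m-1)}$ of the $N$ factors and the lighter one in the rest. Also $q(b_1)=\cdots=q(b_s)$.

Identify $\RR^\infty$ with $V\oplus V\oplus\cdots$, and extend $q$ to it by summing over the blocks.

\begin{claim}\label{cl:level}
Every $r$-coloring of $\RR^\infty$ has a monochromatic tuple of weight $W$ on which $q$ is constant.
\end{claim}

\begin{proof}
We run the ultrafilter argument of \cite{OAI} while keeping track of $q$. Let $S$ be the semigroup of nonempty words over the alphabet $V$. Every word is a vector in $\RR^\infty$, so it has a color, and this coloring extends continuously to the Stone--\v Cech compactification $\beta S$. Recall from \cite{HS} that $\beta S$ is a semigroup in which $x\mapsto xy$ is always continuous and $y\mapsto xy$ is continuous for $x\in S$. It has an idempotent $p$ for which $p(\beta S)p$ is a group.

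Let $u\ge0$, and let $\kappa$ be an element of $(\RR\otimes_\QQ\RR)^s$ modulo constant tuples. Let $L(u,\kappa)$ be the closure in $(\beta S)^s$ of the set of tuples $(x_1,\ldots,x_s)$ of words of equal length that have weight $u$ and satisfy $(q(x_i))_i\equiv\kappa$. Concatenation adds both parameters, so the two continuity properties give
\[
L(u,\kappa)L(u',\kappa')\subseteq L(u+u',\kappa+\kappa').
\]
Moreover, $L(0,0)$ contains the diagonal of $(\beta S)^s$. Define a homomorphism $\theta$ into $p(\beta S)p$ by $\theta([x])=(pxp)(p0p)^{-1}$ for $x\in V$. It follows that if $(k_i)_i$ is the endpoint of a path of weight $u$ with points in $V$, then $(\theta(k_i))_i\in L(u,(q(k_i))_i)$.

Give $(i_1,\ldots,i_m)$ the color of $\theta(b_{i_1}\cdots b_{i_m})$. Take a monochromatic line, with $t$ variable positions say. Its fixed positions contribute diagonal terms, and at each variable position we use the path \eqref{eq:weights}. So the line gives a monochromatic element of $L(W,0)$. The monochromatic tuples form an open subset of $(\beta S)^s$, and therefore one of the tuples of words defining $L(W,0)$ is monochromatic.
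\end{proof}

By compactness, Claim~\ref{cl:level} remains true with $\RR^\infty$ replaced by a finite set $Y_0\subseteq V^n$. Let $c_1,\ldots,c_k$ be the values of $q$ on $Y_0$, and put
\[
Y=\{(x,e_j):\ x\in Y_0,\ q(x)=c_j\}\subseteq V^n\times\RR^k.
\]
Distances within each level set of $q$ are unchanged, so $Y\to(\sqrt W A)_r$.

It remains to see that $Y$ is Ramsey. For $b\in\RR$, the function $\frac14\big((b+tb)^{\otimes2}-(b-tb)^{\otimes2}\big)$ is a tensor quadratic in $t$ of weight $0$, equal to $0$ at $t=0$ and to $b\otimes b$ at $t=1$. Each $c_j$ is a rational combination of tensors $b\otimes b$. Adding a rational combination of these functions to $t\otimes t$, we get a tensor quadratic $p_j$ of weight $1$ with $p_j(0)=0$ and $p_j(1)=-c_j$. Then $q(x)+\sum_jp_j(t_j)$ has weight $1$ and vanishes on $Y$. So $Y$ is Ramsey by Theorem~\ref{thm:oai}(i), and $W^{-1/2}Y$ is the required set.
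\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
A single point is robust. Otherwise let $Y_1=A$, and choose Ramsey sets with $Y_{k+1}\to(Y_k)_k$. After moving $Y_{k+1}$ by an isometry we have $Y_k\subseteq Y_{k+1}$. The union of the sets $Y_k$ is robust.
\end{proof}

\section{Stable sets in Gaussian space}\label{sec:gauss}

In this section $\RR^m$ carries the standard Gaussian measure. For measurable $f\colon\RR^m\to\{0,1\}$ and $0<\rho<1$, let $\NS_\rho(f)=\PP(f(y)\ne f(y'))$, where $y$ and $y'$ are $\rho$-correlated standard Gaussian vectors. The next lemma is where sphericity enters the proof of Theorem~\ref{thm:density}. The vectors in it may be linearly dependent.

\begin{lemma}\label{lem:gauss}
Let $Z\subseteq\RR^n$ be a finite set of unit vectors, all with the same last coordinate $\beta>0$. Let $f_\nu\colon\RR^{m_\nu}\to\{0,1\}$, $\nu\in\NN$, satisfy
\[
\inf_\nu\EE f_\nu>0\qquad\text{and}\qquad\inf_{0<\rho<1}\limsup_{\nu\to\infty}\NS_\rho(f_\nu)=0.
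\]
Let $\Gamma_\nu$ be an $m_\nu\times n$ matrix of independent standard Gaussians. Then
\[
\liminf_{\nu\to\infty}\ \EE\prod_{z\in Z}f_\nu(\Gamma_\nu z)>0.
\]
\end{lemma}

We need three facts about Wiener chaos, all found in \cite{NP}. The $k$-th chaos consists of the polynomials $I_k(u)$, where $u$ is a symmetric tensor of order $k$, and $\EE I_k(u)I_k(v)=k!\langle u,v\rangle$.
\begin{enumerate}
\item[(a)] On polynomials of bounded degree, the $L^2$ and $L^4$ norms are equivalent, uniformly in the dimension.
\item[(b)] The product $I_a(u)I_b(v)$ is $I_{a+b}$ of the symmetrization of $u\otimes v$, plus terms of lower degree.
\item[(c)] Consider a sequence of random vectors whose entries $I_k(u_\nu)$ have fixed orders $k\ge1$. Suppose that the covariance matrices converge and that all contractions $u_\nu\otimes_au_\nu$, $0<a<k$, tend to $0$. Then the vectors converge in law to a centered Gaussian vector with the limiting covariance.
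\end{enumerate}
Fact (c) is the fourth moment theorem of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP}. Splitting polynomials into asymptotically Gaussian pieces, as we do below, is a known technique; see \cite{HMP}.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
It suffices to show that the limit along every free ultrafilter is positive. Fix one, and take all limits in $\nu$ along it. Let $\cH$ be the Hilbert space ultraproduct of the spaces $L^2(\RR^{m_\nu})$, and let $\cH_k\subseteq\cH$ be the ultraproduct of their $k$-th chaoses. If $f^{=k}$ denotes the component of $f$ in the $k$-th chaos, then $\NS_\rho(f)=2\sum_k(1-\rho^k)\|f^{=k}\|_2^2$. So the hypothesis puts $(f_\nu)$ in the closure of $\bigoplus_k\cH_k$.

By (a), multiplication is well defined and continuous on elements of bounded degree. For $k\ge1$, call $\xi\in\cH_k$ \emph{primitive} if it is orthogonal to $\cH_a\cH_{k-a}$ for all $0<a<k$. The primitive elements and the degree $k$ components of these products span a dense subspace of $\cH_k$. By induction on $k$, every element of $\cH_k$ is therefore a limit of polynomials in primitive elements, of total degree at most $k$.

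Hence there are countably many orthonormal primitive elements $\xi_j=(\xi_{j,\nu})_\nu\in\cH_{k_j}$, and continuous functions $p_t$ of finitely many variables, such that
\begin{equation}\label{eq:approx}
\lim_{t\to\infty}\lim_\nu\|p_t(\xi_{1,\nu},\xi_{2,\nu},\ldots)-f_\nu\|_2=0.
\end{equation}
By truncating, we may assume that $0\le p_t\le1$.

Suppose that $(I_k(u_\nu))_\nu$ is primitive and $0<a<k$. By (b), $\langle u_\nu,v_\nu\otimes v'_\nu\rangle\to0$ for all bounded sequences of tensors of orders $a$ and $k-a$. Thus $u_\nu$, viewed as an $m_\nu^a\times m_\nu^{k-a}$ matrix, tends to $0$ in operator norm. It follows that
\[
\|u_\nu\otimes_au_\nu\|\le\|u_\nu\|_{\rm op}\|u_\nu\|\to0.
\]
As a function of $\Gamma_\nu$, the variable $I_k(u_\nu)(\Gamma_\nu z)$ lies in the $k$-th chaos. Its tensor is $u_\nu\otimes z^{\otimes k}$, whose contractions have the same norms as those of $u_\nu$. By (c), the array $(\xi_{j,\nu}(\Gamma_\nu z))_{j,z}$ converges in law to a centered Gaussian array $(X_j^z)$ with
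\[
\EE X_j^zX_{j'}^{z'}=\delta_{jj'}\langle z,z'\rangle^{k_j}.
\]
Each $X^z=(X^z_j)_j$ is a sequence of independent standard Gaussians. By \eqref{eq:approx}, the functions $p_t$ converge in the $L^2$ space of such a sequence to a function $0\le F\le1$, and
\[
\EE F=\lim_\nu\EE f_\nu>0,\qquad \lim_\nu\EE\prod_zf_\nu(\Gamma_\nu z)=\EE\prod_zF(X^z).
\]

By martingale convergence, there are $J$ and a set $Q\subseteq\RR^J$ of positive measure such that, given any value in $Q$ of the first $J$ variables, $F$ vanishes with probability less than $1/(2|Z|)$.

The matrix $(\langle z,z'\rangle^k-\beta^{2k})_{z,z'}$ is the Gram matrix of the tensors $z^{\otimes k}-\beta^ke_n^{\otimes k}$. So we may write $X_j^z=\beta^{k_j}\eta_j+\zeta_j^z$, where the $\eta_j$ are independent standard Gaussians and $\zeta$ is a centered Gaussian array independent of them. With positive probability all $\zeta_j^z$ with $j\le J$ are as small as we please, and $|Z|$ sufficiently small translates of $Q$ intersect in a set of positive measure. Hence, with positive probability, $(X_j^z)_{j\le J}\in Q$ for all $z$.

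The rows $j>J$ of the array are independent of the rows $j\le J$. So, given this event, $\prod_zF(X^z)>0$ with probability at least $1/2$.
\end{proof}

\section{Stable functions and cells}\label{sec:cells}

Fix a countable field $K\subseteq\RR$ that contains the square roots of its positive elements. Let $M=K^\infty$ be the discrete group of finitely supported sequences over $K$. Let $\fS$ be the group of finitely supported permutations of the coordinates, and let $\fS_n$ be the subgroup fixing $1,\ldots,n$.

A \emph{system} is a standard probability space $(\Omega,\mu)$ with a measure preserving action of $M\rtimes\fS$, such that the functions fixed by some $\fS_n$ are dense in $L^2(\mu)$. A \emph{factor} is an invariant sub-$\sigma$-algebra. Functions on $\Omega$ are real valued. We denote the action of $x\in M$ by $T^x$ and put $T^xf=f\circ T^x$. The spectral measure $\sigma_f$ on the dual group $\widehat M$ is defined by $\langle T^xf,f\rangle=\int\chi(x)\,d\sigma_f(\chi)$.

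For a character $\chi$ of the additive group $K$, put $\|\chi\|=|\xi|$ if $\chi(t)=e^{i\xi t}$ for some $\xi\in\RR$, and $\|\chi\|=\infty$ otherwise. We will use discrete versions of the Gaussian distribution that annihilate all discontinuous characters in the limit.

\begin{claim}\label{cl:gamma}
There are probability measures $\gamma_l$ on $K$ with $\int\chi\,d\gamma_l\to e^{-\|\chi\|^2/2}$ for every $\chi\in\widehat K$. In particular, $\gamma_l$ converges weakly to the standard Gaussian measure on $\RR$.
\end{claim}

\begin{proof}
Let $\varphi$ be the standard Gaussian density, and let $(\Phi_l)$ be a F\o lner sequence in $K/\ZZ$. Give mass $\varphi(x)/|\Phi_l|$ to each $x\in K$ with $x+\ZZ\in\Phi_l$. By Poisson summation,
\[
\sum_{k\in\ZZ}\varphi(x+k)\chi(x+k)=\sum_{\xi:\ e^{i\xi}=\chi(1)}e^{-\xi^2/2}\,\chi(x)e^{-i\xi x}.
\]
Each function $\chi(x)e^{-i\xi x}$ here is a character of $K/\ZZ$, so its average over $\Phi_l$ tends to $0$ unless it is trivial. This gives the stated limit. The total mass tends to $1$, so we may normalize.
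\end{proof}

A character of $M$ is a sequence $\chi=(\chi_j)$ of characters of $K$. Put
\[
c_N(\chi)=\frac1N\sum_{N<j\le2N}\|\chi_j\|^2,\qquad c(\chi)=\limsup_{N\to\infty}c_N(\chi),\qquad\Xi=\{\chi:\ c(\chi)<\infty\}.
\]
The set $\Xi$ is Borel and $\fS$-invariant. A \emph{gauge} is a function $\psi(h)=\int|1-\chi(h)|^2\,d\sigma(\chi)$ on $M$, where $\sigma$ is a finite measure on $\Xi$. Sums of gauges are gauges. We call $f\in L^2(\mu)$ \emph{stable} if there is a gauge $\psi$ with $\|T^hf-f\|_2^2\le\psi(h)$ for all $h\in M$.

\begin{claim}\label{cl:spectral}
In any system, the following hold for every $f\in L^2(\mu)$.
\begin{enumerate}
\item[(i)] For $\sigma_f$-almost every $\chi\notin\Xi$ we have $\sum_{N<j\le2N}\min\{\|\chi_j\|^2/N,1\}\to\infty$ as $N\to\infty$.
\item[(ii)] The function $f$ is stable if and only if $\sigma_f$ is concentrated on $\Xi$.
\end{enumerate}
\end{claim}

\begin{proof}
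The functions whose spectral measure vanishes on a given Borel set form a closed subspace. So in (i) we may assume that $f$, and hence $\sigma_f$, is $\fS_n$-invariant. By de Finetti's theorem, $(\chi_j)_{j>n}$ is then a mixture of i.i.d.\ sequences. For a component in which $\|\chi_j\|^2$ has finite mean, the strong law of large numbers gives $\chi\in\Xi$ almost surely. For the other components, apply the strong law to $\min\{\|\chi_j\|^2,L\}$ and let $L\to\infty$.

The ``if'' part of (ii) follows from $\|T^hf-f\|_2^2=\int|1-\chi(h)|^2\,d\sigma_f$. Conversely, suppose that $f$ is stable, with a gauge given by $\sigma$. Take $h=tN^{-1/2}\sum_{N<j\le2N}g_je_j$, where $t>0$ is rational and the $g_j$ are independent with law $\gamma_l$. Averaging and letting $l\to\infty$, we get
\[
\int(1-e^{-t^2c_N/2})\,d\sigma_f\le\int(1-e^{-t^2c_N/2})\,d\sigma.
\]
Let $N\to\infty$. By (i) we obtain $\sigma_f(\widehat M\setminus\Xi)\le\int(1-e^{-t^2c/2})\,d\sigma$, and the right side tends to $0$ with $t$.
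\end{proof}

So the stable functions form a closed invariant subspace. It contains the constants and is closed under $f\mapsto|f|$. It therefore equals $L^2(\cI)$ for a factor $\cI$, which we call the \emph{stable factor}.

\begin{definition}
A \emph{cell structure} is a measurable family of equivalence relations $\sim_\omega$ on $M$, indexed by $\omega\in\Omega$, with the following properties.
\begin{enumerate}
\item[(i)] Almost surely, $x\sim_{T^h\omega}x'$ if and only if $x+h\sim_\omega x'+h$.
\item[(ii)] There is a gauge $\psi$ with $\mu\{\omega:\ 0\not\sim_\omega h\}\le\psi(h)$ for all $h$.
\end{enumerate}
The equivalence classes are called \emph{cells}.
\end{definition}

The common refinement of two cell structures is a cell structure. Translation by $h$ changes the event $\{x\sim x'\}$ by a set of measure at most $2\psi(h)$, so this event belongs to $\cI$.

Now let $\cY\supseteq\cI$ be a factor, and let $\mu=\int\mu_\omega\,d\mu(\omega)$ be the disintegration of $\mu$ over $\cY$. The relative product $\int\mu_\omega\times\mu_\omega\,d\mu(\omega)$ on $\Omega^2$ is again a system under the diagonal action, because the functions $f\otimes g$ with $f,g$ bounded and fixed by some $\fS_n$ span a dense subspace. See \cite{F81} for these constructions.

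\begin{definition}\label{def:compact}
A function $f\in L^2(\mu)$ is \emph{compact over $\cY$} if for every $\epsilon>0$ there are a cell structure, a set $C\in\cY$ with $\mu(C)>1-\epsilon$, and an integer $r$ such that the following holds. For almost every $\omega$ and every cell $Q$ of $\sim_\omega$, the functions
\[
T^xf\qquad(x\in Q,\ T^x\omega\in C)
\]
can be split into $r$ classes of diameter at most $\epsilon$ in $L^2(\mu_\omega)$.
\end{definition}

Bounded $\cY$-measurable functions are compact. Compactness is preserved by the action, by $f\mapsto|f|$, and by linear combinations (take common refinements). It is also preserved by $L^2$ limits. Indeed,
\[
\|T^xf-T^xf'\|_{L^2(\mu_\omega)}=\|f-f'\|_{L^2(\mu_{T^x\omega})},
\]
and we may remove from $C$ the small set of $\omega$ for which $\|f-f'\|_{L^2(\mu_\omega)}$ is large. So the compact functions form the space $L^2(\cY^+)$ of a factor $\cY^+\supseteq\cY$. The main result of this section is that $\cY^+$ accounts for all stable functions on the relative product.

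\begin{lemma}\label{lem:kernel}
Let $\cY\supseteq\cI$ be a factor and let $|F|\le1$. The spectral measure of $F\otimes F$ in the relative product over $\cY$ satisfies
\[
\sigma_{F\otimes F}(\Xi)\le\|\EE(F\mid\cY^+)\|_2^2.
\]
\end{lemma}

\begin{proof}
By a \emph{stable kernel} we mean a bounded stable function $L$ on the relative product. It acts on almost every $L^2(\mu_\omega)$ as the Hilbert--Schmidt operator
\[
(Lg)(\omega_1)=\int L(\omega_1,\omega_2)g(\omega_2)\,d\mu_{\omega_1}(\omega_2).
\]
Adjoints and translates of stable kernels are stable kernels. So are compositions, since
\[
\|T^h(LL')-LL'\|_2\le\|L\|_\infty\|T^hL'-L'\|_2+\|L'\|_\infty\|T^hL-L\|_2.
\]

\begin{claim}\label{cl:compact}
If $L$ is a stable kernel and $g$ is bounded, then $Lg$ is compact over $\cY$.
\end{claim}

\begin{proof}
Assume that $|L|,|g|\le1$, and let $0<\epsilon<1$. In each space $L^2(\mu_\omega)$, let $E$ be the spectral projection of $LL^*$ for the eigenvalues greater than $\epsilon^2$. It has rank at most $\epsilon^{-2}$, and $\|(1-E)L\|_{\rm op}\le\epsilon$. With $\phi(t)=t^{-1}1_{t>\epsilon^2}$ we have $E=L\phi(L^*L)L^*$, that is,
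\[
E(\omega_1,\omega_2)=\big\langle\phi(L^*L)L(\omega_2,\cdot),\,L(\omega_1,\cdot)\big\rangle.
\]
On $[0,1]$ the function $\phi$ is a bounded pointwise limit of polynomials. So $E$ is a bounded pointwise limit of stable kernels, and is itself a stable kernel.

Put $E_x=T^xE$. Join $x$ and $x'$ if $\|E_x-E_{x'}\|_{\rm HS}<1$ on $L^2(\mu_\omega)$, and let the cells of $\sim_\omega$ be the components of this graph. This is a cell structure, because $\mu\{0\not\sim h\}\le\|T^hE-E\|_2^2$. We will show that the ranges of the projections $E_x$, for $x$ in one cell, span a space of dimension at most $\epsilon^{-4}$.

Let $\cA$ be the countable set of nonempty finite products of the $E_x$. For $P,P'\in\cA$, consider the function
\[
\omega_1\mapsto\int P(\omega_1,\omega_2)P'(\omega_1,\omega_2)\,d\mu_{\omega_1}(\omega_2).
\]
It is the conditional expectation of a stable function with respect to the first coordinate, so it is stable. Since $\cI\subseteq\cY$, it is constant on almost every fiber. Thus, for almost every $\omega$ and $\mu_\omega$-almost every $\omega_1$,
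\begin{equation}\label{eq:row}
\langle P(\omega_1,\cdot),P'(\omega_1,\cdot)\rangle_{L^2(\mu_\omega)}=\langle P,P'\rangle_{\rm HS}\qquad\text{for all }P,P'\in\cA.
\end{equation}

Fix such an $\omega$ and a point $x\in M$. For $P\in\cA E_x$, almost every row $P(\omega_1,\cdot)$ lies in $\ran E_x$. Choose one $\omega_1$ for which this and \eqref{eq:row} hold throughout. Then $P\mapsto P(\omega_1,\cdot)$ embeds the linear span of $\cA E_x$ isometrically into $\ran E_x$. So this span has dimension at most $\epsilon^{-2}$. Its elements have rank at most $\epsilon^{-2}$, and hence all their ranges lie in one space $V_x$ of dimension at most $\epsilon^{-4}$.

If $y$ and $y'$ are joined, then $E_{y'}E_yE_{y'}$ is invertible on $\ran E_{y'}$, so $E_{y'}$ maps $\ran E_y$ onto $\ran E_{y'}$. Multiplying along a path of the graph, we get $\ran E_y\subseteq V_x$ for every $y\sim_\omega x$. For these $y$, the function $T^y(Lg)=(T^yL)(T^yg)$ is within $\epsilon$ of the unit ball of $V_x$. So these functions split into classes of diameter at most $3\epsilon$, and the number of classes depends only on $\epsilon$.
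\end{proof}

Put $F^+=\EE(F\mid\cY^+)$. By Claim~\ref{cl:compact}, for every stable kernel $L$ and bounded $g$ we have
\[
\langle L,(F-F^+)\otimes g\rangle=\langle Lg,F-F^+\rangle=0.
\]
The same holds with the two coordinates exchanged. So $F\otimes F$ and $F^+\otimes F^+$ have the same projection onto the stable functions. By Claim~\ref{cl:spectral}(ii), the squared norm of this projection is $\sigma_{F\otimes F}(\Xi)$. It is at most $\|F^+\otimes F^+\|_2^2\le\|F^+\|_2^2$.
\end{proof}

\section{Subsets of robust configurations are density Ramsey}\label{sec:density}

Let $U$ be robust, and let $A\subseteq U$ have $s\ge2$ points. (The case of one point is trivial.) Every finite $Z\subseteq U$ is Ramsey, and hence spherical \cite{EGMRSS}. By compactness, for every $r$ there is a finite $Z'\subseteq U$ with $Z'\to(Z)_r$. Choose the field $K$ of Section~\ref{sec:cells} so that $U\subseteq M$.

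We count copies using a random linear map $\iota\colon K^n\to M$. It depends on integer parameters $N_0,N_1,l_1,\ldots,N_s,l_s$, with $N_0\ge n$ and $N_{k+1}\ge2N_k$. For $1\le k\le s$, put
\[
J_k=\{N_k+1,\ldots,2N_k\},\qquad\alpha_k=\Big(\frac{1-N_0^{-4}}{sN_k}\Big)^{1/2}.
\]
For $j\in J_k$, choose a vector $g_j\in K^n$ with entries of law $\gamma_{l_k}$ and a uniformly random sign $\epsilon_j$, all independently. Define
\[
\sG_kz=\alpha_k\sum_{j\in J_k}\epsilon_j\langle g_j,z\rangle e_j,\qquad\sG=\sG_1+\cdots+\sG_s.
\]
The map $\sG$ is typically close to an isometry, and we correct it in $n$ further coordinates. If $0<I-\sG^\top\sG<2N_0^{-4}I$ as quadratic forms, let $\sC$ be the map into the span of $e_{N_0+1},\ldots,e_{N_0+n}$ given by the Cholesky factorization $\sC^\top\sC=I-\sG^\top\sG$. Its entries are in $K$. Otherwise let $\sC=0$. Put $\iota=\sG+\sC$, and note that $\sC$ does not depend on the signs.

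We write
\[
\Lim=\lim_{N_0}\ \lim_{N_1}\lim_{l_1}\ \cdots\ \lim_{N_s}\lim_{l_s},
\]
where each limit is taken along a fixed free ultrafilter. By Claim~\ref{cl:gamma} and the law of large numbers, applied to each $\sG_k^\top\sG_k$,
\begin{equation}\label{eq:isometry}
\Lim\PP(\iota\text{ is an isometric embedding})=1.
\end{equation}
In a given system, for a finite set $Z\subseteq K^n$, an event $C$ and a cell structure $\sim$, define
\[
\Lambda(Z,C,\sim)=\Lim\EE\,\mu\{\omega:\ T^{\iota z}\omega\in C\text{ and }\iota z\sim_\omega\iota z'\text{ for all }z,z'\in Z\}.
\]
Call a factor $\cY\supseteq\cI$ \emph{recurrent} if for every finite $Z\subseteq U$, every $C\in\cY$ of positive measure and every cell structure $\sim$, there are $n$ and a copy $Z^*\subseteq K^n$ of $Z$ with $\Lambda(Z^*,C,\sim)>0$.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Suppose that for some $\delta>0$ every finite configuration has an $A$-free subset of relative size at least $\delta$. We reach a contradiction in four steps.

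\medskip
\noindent\textbf{Step 1:} There are a system and an event $B$ with $\mu(B)\ge\delta$ such that $\bigcap_{x\in A^*}T^{-x}B=\emptyset$ for every copy $A^*\subseteq M$ of $A$.
\medskip

Let $\Omega\subseteq\{0,1\}^M$ be the compact space of $A$-free subsets of $M$. The group $M\rtimes\fS$ acts on it, with $T^x\omega=\omega-x$. Let $B$ be the clopen set $\{\omega:\ 0\in\omega\}$.

In each term $\Phi$ of a F\o lner sequence of $K^n$, choose an $A$-free set $\omega$ of size at least $\delta|\Phi|$, and consider the law of $T^x\omega$ for uniformly random $x\in\Phi$. A weak limit point of these laws is $K^n$-invariant and gives $B$ measure at least $\delta$. Average it over the permutations of the first $n$ coordinates, and let $\mu$ be a weak limit point as $n\to\infty$. Then $\mu$ is invariant under $M\rtimes\fS$. Every cylinder function is fixed by some $\fS_n$, so $(\Omega,\mu)$ is a system.

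\medskip
\noindent\textbf{Step 2:} The stable factor $\cI$ is recurrent.
\medskip

Let $Z$, $C\in\cI$ and $\sim$ be given, with $Z\subseteq K^{n-1}$. Since $Z$ is spherical, some point of $K^{n-1}$ is equidistant from its points; this is a linear condition over $K$. Let $Z^*\subseteq K^n$ be the translate of $Z$ in which this point is moved to $e_n$. All points of $Z^*$ have last coordinate $1$ and the same norm $R\ge1$.

Let $F_\omega(x)$ be the indicator that $\omega\in C$, $T^x\omega\in C$ and $0\sim_\omega x$. There is a gauge $\psi$, given by a measure $\sigma$ on $\Xi$, such that
\begin{equation}\label{eq:gauge}
\mu\{\omega:\ F_\omega(x)\ne F_\omega(x')\}\le\psi(x-x').
\end{equation}
In this step, $o(1)$ refers to $N_0\to\infty$ and is uniform in the other parameters of $\iota$.

Call a real vector $h$ \emph{negligible} if it is supported on the coordinates $j>N_0$ and $|h_j|\le6Rj^{-2}$ for all $j$. For example, $\sC z$ is negligible for $z\in Z^*$. If $\chi\in\Xi$, then $\|\chi_j\|=O(\sqrt j)$ for large $j$, so $\sum_{j>N_0}\|\chi_j\|j^{-2}\to0$. By dominated convergence,
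\begin{equation}\label{eq:negligible}
\psi(h)=o(1)\quad\text{uniformly over negligible }h\in M.
\end{equation}

Let $J=\bigcup_kJ_k$, and let $\sD$ be the diagonal matrix on $\RR^J$ with entry $R\alpha_k$ on $J_k$. For $v\in\RR^J$, let $\lfloor v\rfloor\in M$ be obtained by rounding each $v_j$ down to a multiple of $j^{-2}$. Define
\[
f_\omega(y)=F_\omega(\lfloor\sD y\rfloor),\qquad y\in\RR^J.
\]
Let $\Gamma$ be a $J\times n$ standard Gaussian matrix. By Claim~\ref{cl:gamma}, we can couple the vectors $\epsilon_jg_j$, $j\in J_k$, so that they converge in probability to the rows of $\Gamma$ as $l_k\to\infty$. Then $\iota z-\lfloor\sD\Gamma z/R\rfloor$ is negligible for all $z\in Z^*$, with limiting probability $1$. By \eqref{eq:gauge} and \eqref{eq:negligible},
\begin{equation}\label{eq:count}
\Lambda(Z^*,C,\sim)\ge\Lim\int\EE\prod_{z\in Z^*}f_\omega(\Gamma z/R)\,d\mu(\omega).
\end{equation}

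We now check the hypotheses of Lemma~\ref{lem:gauss} on average over $\omega$. Let $y$ be standard Gaussian in $\RR^J$. If $\chi_j(x)=e^{i\xi_jx}$ for $j\in J$, then $\EE\langle\xi,\sD y\rangle^2\le R^2\max_kc_{N_k}(\chi)$. So if $t>0$ is fixed and a random $h\in M$ differs from $t\sD y$ by a negligible vector, then
\begin{equation}\label{eq:tau}
\EE\psi(h)\le\tau(t)+o(1),\qquad\text{where }\ \tau(t)=\int\min\{4,t^2R^2c(\chi)\}\,d\sigma(\chi).
\end{equation}
Here $\tau(t)\to0$ as $t\to0$. From \eqref{eq:gauge} and \eqref{eq:tau} we obtain
\begin{equation}\label{eq:ns}
\int\NS_\rho(f_\omega)\,d\mu(\omega)\le\tau\big(\sqrt{2-2\rho}\big)+o(1).
\end{equation}

Next put $p(t)=\int\EE F_\omega(\lfloor t\sD y\rfloor)\,d\mu(\omega)$. Since $F_\omega(0)=1_C(\omega)$, we have $p(t)\ge\mu(C)-\tau(t)-o(1)$. Also $F_\omega(x)F_\omega(x')\le F_{T^{x'}\omega}(x-x')$. Apply this to two independent copies $x,x'$ of $\lfloor t\sD y\rfloor$. The Cauchy--Schwarz inequality, \eqref{eq:gauge} and \eqref{eq:negligible} give
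\[
p(\sqrt2\,t)\ge p(t)^2-o(1).
\]
Start from a sufficiently small $t=2^{-k/2}$ and iterate $k$ times. We find $a>0$ such that $p(1)\ge2a$ for all large $N_0$. So $\EE f_\omega\ge a$ on a set of $\omega$ of measure at least $a$.

Suppose that the right side of \eqref{eq:count} is $0$. Choose $\rho_m\in(0,1)$ with $\tau(\sqrt{2-2\rho_m})<a4^{-m}/2$ for $m\ge1$. Given $\nu$, choose parameters for which $p(1)\ge2a$, the integral in \eqref{eq:count} is less than $a/(2\nu)$, and the integral in \eqref{eq:ns} is less than $a4^{-m}/2$ for $\rho=\rho_m$, $m\le\nu$. By Markov's inequality, there is an $\omega$ with
\[
\EE f_\omega\ge a,\qquad\NS_{\rho_m}(f_\omega)\le2^{-m}\quad(m\le\nu),\qquad\EE\prod_{z\in Z^*}f_\omega(\Gamma z/R)\le\frac1\nu.
\]
These functions, for $\nu=1,2,\ldots$, contradict Lemma~\ref{lem:gauss} applied to $Z^*/R$. Hence $\Lambda(Z^*,C,\sim)>0$.

\medskip
\noindent\textbf{Step 3:} If $\cY$ is recurrent, then so is $\cY^+$.
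\medskip

Let $Z\subseteq U$, a cell structure $\sim$, and $D\in\cY^+$ with $\mu(D)=2\beta>0$ be given. The set $C_0=\{\omega:\ \mu_\omega(D)\ge\beta\}$ belongs to $\cY$ and has measure at least $\beta$. Choose $0<\epsilon<\beta$ with $|Z|\epsilon^2\le\beta/2$. Definition~\ref{def:compact}, applied to $1_D$, provides a cell structure, a set $C\in\cY$ and an integer $r$. Let $\approx$ be the common refinement of this cell structure and $\sim$, and note that $\mu(C\cap C_0)>0$.

Since $U$ is robust and $\cY$ is recurrent, there is a finite set $Z'\subseteq K^n$ with
\[
Z'\to(Z)_r\qquad\text{and}\qquad\Lambda(Z',C\cap C_0,\approx)>0.
\]
Fix $\iota$ and a typical $\omega$ in the event counted by this last quantity. Color each $z\in Z'$ by the class of $T^{\iota z}1_D$, and take a monochromatic copy $Z^*$ of $Z$. The sets $T^{-\iota z}D$, $z\in Z^*$, have $\mu_\omega$-measure at least $\beta$, and their symmetric differences have $\mu_\omega$-measure at most $\epsilon^2$. Therefore
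\[
\mu_\omega\Big(\bigcap_{z\in Z^*}T^{-\iota z}D\Big)\ge\frac\beta2.
\]
The event that $\iota Z^*$ lies in one cell of $\sim$ belongs to $\cI\subseteq\cY$ and contains $\omega$, so it has full $\mu_\omega$-measure. Integrating, and summing over the finitely many copies $Z^*$ of $Z$ in $Z'$, we get
\[
\sum_{Z^*}\Lambda(Z^*,D,\sim)\ge\frac\beta2\,\Lambda(Z',C\cap C_0,\approx)>0.
\]

\medskip
\noindent\textbf{Step 4:} Put $\cY_0=\cI$ and $\cY_{k+1}=\cY_k^+$. Let $z_1,\ldots,z_s\in K^n$ be distinct, and let $|f_1|,\ldots,|f_s|\le1$. If $\EE(f_i\mid\cY_{s-1})=0$ for some $i$, then
\begin{equation}\label{eq:vanish}
\Lim\EE\int\prod_{k=1}^sT^{\iota z_k}f_k\,d\mu=0.
\end{equation}

Write $\Delta_hF=F\cdot T^hF$. Let $\sG_k'$ be obtained from $\sG_k$ by resampling the signs, and for $k\ne i$ put $d_k=(\sG_k'-\sG_k)(z_i-z_k)$.

Fix all the vectors $g_j$, and hence $\sC$. Translate the integrand in \eqref{eq:vanish} by $-\sum_k\sG_kz_k$, which does not change the integral. After this, the $k$-th factor does not depend on the signs in $J_k$. For each $k\ne i$ in turn, apply the Cauchy--Schwarz inequality to remove the copies of the $k$-th factor, duplicating the signs in $J_k$. This gives the usual box norm bound
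\[
\Big|\EE_{\rm signs}\int\prod_kT^{\iota z_k}f_k\,d\mu\Big|^{2^{s-1}}\le\EE_{\rm signs}\int\Big(\prod_{k\ne i}\Delta_{d_k}\Big)f_i\,d\mu.
\]
The term $\sC z_i$ has disappeared from the right side, by translation invariance. Squaring, averaging over the $g_j$ and using Jensen's inequality, we get
\begin{equation}\label{eq:box}
\Big|\EE\int\prod_kT^{\iota z_k}f_k\,d\mu\Big|^{2^s}\le\EE\,\Big\|\EE\Big(\Big(\prod_{k\ne i}\Delta_{d_k}\Big)f_i\ \Big|\ \cY_0\Big)\Big\|_2^2.
\end{equation}

By Claim~\ref{cl:gamma}, for every character $\chi$,
\[
\lim_{l_k}\EE\chi(d_k)=\prod_{j\in J_k}\frac{1+\exp\big(-2\alpha_k^2\|z_i-z_k\|^2\|\chi_j\|^2\big)}2.
\]
This product lies in $[0,1]$. It tends to $0$ as $N_k\to\infty$ whenever the sum in Claim~\ref{cl:spectral}(i) tends to infinity, since $\frac12(1+e^{-x})\le e^{-\min\{x,1\}/4}$. For a factor $\cY\supseteq\cI$ and a fixed $|F|\le1$, we have $\|\EE(\Delta_hF\mid\cY)\|_2^2=\int\chi(h)\,d\sigma_{F\otimes F}$, with the spectral measure taken in the relative product over $\cY$. So Claim~\ref{cl:spectral}(i) and Lemma~\ref{lem:kernel} give
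\begin{equation}\label{eq:descent}
\lim_{N_k}\lim_{l_k}\EE\|\EE(\Delta_{d_k}F\mid\cY)\|_2^2\le\sigma_{F\otimes F}(\Xi)\le\|\EE(F\mid\cY^+)\|_2^2.
\end{equation}

The vectors $d_k$ are independent and take countably many values. Hence the limits in $N_k$ and $l_k$ commute with the expectation over the $d_{k'}$ with $k'<k$. Apply \eqref{eq:descent} to the right side of \eqref{eq:box} for each $k\ne i$, in decreasing order. After these $s-1$ applications, its limit is bounded by $\|\EE(f_i\mid\cY_{s-1})\|_2^2=0$. This proves \eqref{eq:vanish}.

\medskip
To finish, let $f=\EE(1_B\mid\cY_{s-1})$ and $C=\{f\ge\delta/2\}$, so that $\mu(C)>0$. By Steps 2 and 3, the factor $\cY_{s-1}$ is recurrent. So some copy $A^*\subseteq K^n$ of $A$ has $\Lambda(A^*,C,\sim)>0$, where $\sim$ is the structure with a single cell. By Step 4, we may replace the factors $1_B$ by $f$ one at a time, and therefore
\[
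\Lim\EE\int\prod_{z\in A^*}T^{\iota z}1_B\,d\mu=\Lim\EE\int\prod_{z\in A^*}T^{\iota z}f\,d\mu\ge\Big(\frac\delta2\Big)^s\Lambda(A^*,C,\sim)>0.
\]
But the left side is $0$ by Step 1 and \eqref{eq:isometry}. This contradiction proves the theorem.
\end{proof}

\section{Concluding remarks}

The proof of Theorem~\ref{thm:density} uses compactness and ultrafilter limits, and it gives no bound on the dimension or the size of the host. For simplices, dimension $O(\log(1/\delta))$ suffices \cite{FR90}.

\begin{question}
For a given Ramsey set, how large must the dimension of a host for density $\delta$ be?
\end{question}

The coloring hosts in Proposition~\ref{prop:host} are themselves Ramsey. Our density hosts come from F\o lner sets of the translation group, and these are not spherical.

\begin{question}
Can the density host in Theorem~\ref{thm:main} always be chosen spherical, or even Ramsey?
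\end{question}

\end{document}
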